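\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\ex}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\codim}{codim}

\title{Delta invariants of general Fano complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the delta invariant of a general complete intersection of codimension at least three whose dimension is at least a fixed multiple of its coindex. It is attained by the blow-up of any point. The proof bounds an arbitrary divisorial valuation by linear weights on a tangent space, using a Wronskian along an arc.
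\end{abstract}

\maketitle

\section{Introduction}

The delta invariant $\delta(X)$ of a Fano manifold, introduced in \cite{FO,BJ}, measures how far $X$ is from being K-unstable. One has $\delta(X)>1$ exactly when $X$ is K-stable \cite{LXZ}, and then $X$ carries a K\"ahler--Einstein metric. Since $\delta(X)$ is an infimum over all divisors over $X$, its value is hard to find when $X$ has no symmetries.

Smooth Fano complete intersections other than linear spaces and quadrics are expected to be K-stable. For hypersurfaces, see \cite{AZ22,AZ23} and the recent work \cite{LX}, which covers cubics, quartics and dimension at most twice the degree. In higher codimension the known cases include intersections of two quadrics \cite{AGP} and several classes of index one \cite{Zhu,AZ23,Hu}. Campo, DeVleming and Duarte Guerreiro \cite{CDG} proved that the general member is K-stable, solving a problem of Xu and Zhuang \cite{XZ}. They exhibit one K-stable member and use openness, which does not determine $\delta$. Exact values are known for del Pezzo surfaces; for instance a general cubic surface has $\delta=27/17$ by \cite{AZ22}.

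We determine $\delta$ for general complete intersections of large index. If $X\subset\bP^{n+c}$ is a complete intersection of dimension $n$ and multidegree $(d_1,\dots,d_c)$ with all $d_j\ge2$, put
\[
e=\sum_{j=1}^c(d_j-1),\qquad h=\sum_{j=1}^c\Big(1+\frac12+\dots+\frac1{d_j-1}\Big).
\]
Thus $e$ is the coindex and $\iota_X=n+1-e$ is the index.

\begin{theorem}\label{t:main}
There is an absolute constant $C$ with the following property. If $c\ge3$ and $n\ge Ce$, then a general complete intersection $X\subset\bP^{n+c}$ of multidegree $(d_1,\dots,d_c)$ satisfies
\[
\delta(X)=\frac{n(n+1)}{\iota_X\,(n+h)}.
\]
The infimum is attained by the exceptional divisor of the blow-up of any point of $X$. In particular, the local delta invariant is the same at all points.
\end{theorem}

Since $e\ge h>1$, this number exceeds $1$, so in this range we recover the theorem of \cite{CDG} with the optimal constant. The codimension or the degrees may grow linearly with $n$. The first examples are as follows.

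\begin{corollary}\label{c:main}
Let $c\ge3$ and $n\ge2Cc$. A general $n$-dimensional intersection of $c$ quadrics, respectively of $c$ cubics, has delta invariant
\[
\frac{n(n+1)}{(n+1-c)(n+c)},\qquad\text{respectively}\qquad\frac{2n(n+1)}{(n+1-2c)(2n+3c)}.
\]
\end{corollary}

We have not tried to optimize $C$, and we do not settle the conjecture for all smooth members. Some hypothesis in Theorem \ref{t:main} is necessary: for cubic surfaces the formula would give $12/7$.

\subsection{Outline of the proof}

The Taylor coefficients of the equations of $X$ at a point $p$ give $e$ forms on $T_pX$. If they are a regular sequence, Pukhlikov's hypertangent divisors \cite{Puk} describe the leading terms at $p$ of all sections of $\cO_X(m)$. In Section \ref{s:prelim} we study the resulting algebra. To any choice of linear weights on $T_pX$ we attach a number, the excess, using Okounkov bodies.

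In Section \ref{s:forms} we prove a sharp bound for the excess, valid for all systems of forms outside a set of codimension greater than $n$. As in the method of Abban and Zhuang \cite{AZ22}, the bound comes from restricting to well chosen flags; here we average over many of them.

In Section \ref{s:delta} we show that the excess controls every divisor over $X$. The tool is the classical Wronskian determinant of a linear system, taken at an arc transversal to the divisor. Section \ref{s:results} combines these steps.

\begin{question}
Does the formula of Theorem \ref{t:main} hold whenever $c\ge3$, $\iota_X\ge2$ and $n$ is large?
\end{question}

\section{Preliminaries}\label{s:prelim}

The ground field is $\bC$. We use the same letter for a quadratic form and its symmetric bilinear form.

\subsection{The contact algebra}

Let $T$ be a vector space of dimension $n$ and let $g=(g_1,\dots,g_e)$ be a regular sequence of forms in $\bC[T]$, of degrees $2\le k_1\le\dots\le k_e$. Put $h(g)=\sum_a 1/(k_a-1)$. Let $G_m=G_m(g)\subset\bC[T]$ be spanned by the products $\varphi g^\gamma$, where $\varphi$ is a form and
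\[
\deg\varphi+\sum_a\gamma_a(k_a-1)\le m.
\]
This is a graded subspace contained in degrees at most $2m$, and $G_mG_{m'}\subset G_{m+m'}$. It is unchanged by an invertible linear substitution among the quadrics of $g$.

The ring $\bC[T]$ is free over $\bC[g_1,\dots,g_e]$. Letting $\varphi$ run through a homogeneous basis, we obtain a basis of $G_m$. Hence
\begin{equation}\label{e:hilb}
\sum_m\dim G_m\,z^m=\frac1{(1-z)^{n+1}}\prod_a\frac{1-z^{k_a}}{1-z^{k_a-1}},
\end{equation}
and $\dim G_m$ is asymptotic to a positive multiple of $m^n$.

\subsection{The excess of a weight}

A \emph{weight} on $T$ is a function $b\colon T\setminus\{0\}\to\bR$ of the form
\[
b\Big(\sum x_iv_i\Big)=\max\{b_i : x_i\ne0\}
\]
for some basis $v_1,\dots,v_n$, which we call \emph{adapted}. Put $|b|=\sum b_i$. A weight is the same as a real filtration of $T$, so any two weights have a common adapted basis. Given any basis, the weight $b'$ adapted to it and agreeing with $b$ on it satisfies $b\le b'$.

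Let $\xi_1,\dots,\xi_n$ be the coordinates of an adapted basis and let $\nu_b$ be the monomial valuation with $\nu_b(\xi_i)=b_i$. It depends only on $b$. Let $\wt_b(G_m)$ be the sum of the values of $\nu_b$ on a basis of $G_m$ compatible with the filtration by $\nu_b$. The \emph{excess} of $b$ is
\[
\ex(g,b)=\lim_{m\to\infty}\frac{(n+1)\wt_b(G_m)}{m\dim G_m}-|b|.
\]

By an \emph{order} we mean a total order on $\bZ^n$ compatible with addition. Given one, let $\Gamma_m$ be the set of smallest exponents of the nonzero elements of $G_m$. Taking the coefficients of $\xi^\alpha$ for $\alpha\in\Gamma_m$ is an isomorphism $G_m\to\bC^{\Gamma_m}$. Expanding its determinant gives
\begin{equation}\label{e:wt}
\wt_b(G_m)\le\sum_{\alpha\in\Gamma_m}b\cdot\alpha .
\end{equation}
Equality holds if the order \emph{refines} $b$, that is, if it first compares $b\cdot\alpha$.

The semigroup $\bigcup_m\Gamma_m\times\{m\}$ generates $\bZ^{n+1}$, since $1,\xi_i\in G_1$. By the theory of Okounkov bodies \cite[Th\'eor\`eme 1.12]{Bou}, the sets $\frac1m\Gamma_m$ equidistribute in a convex body. Let $w\in\bR^n$ be $n+1$ times its barycentre. It follows that the limit defining $\ex$ exists and that
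\begin{equation}\label{e:w}
\ex(g,b)\le\sum_i(w_i-1)b_i,
\end{equation}
with equality if the order refines $b$.

\begin{lemma}\label{l:ray}
If $\alpha\in\Gamma_m$ with $m>0$, then $w_i\ge\alpha_i/m$. In particular $w_i\ge1$.
\end{lemma}

\begin{proof}
The number $w_i$ is the mean of $y_i$ on the closed convex cone spanned by the semigroup, for the measure $\exp(-y_{n+1})\,dy$. A line with direction $(\alpha/m,1)$ which meets the cone does so in a half-line, at whose endpoint $y_i\ge0$. So the mean of $y_i$ on each such half-line is at least $\alpha_i/m$.
\end{proof}

\begin{lemma}\label{l:rules}
\begin{enumerate}[(i)]
\item If $b\le b'$, then $\ex(g,b)\le\ex(g,b')$.
\item Let $\omega$ be a second weight. In a basis adapted to both $b$ and $\omega$, let $\bar g_a$ be the part of $g_a$ of lowest $\omega$-weight. If $\bar g$ is a regular sequence, then $\ex(g,b)\le\ex(\bar g,b)$.
\item If $(T,g,b)$ is the direct sum of $(T',g',b')$ and $(T'',g'',b'')$, then $\ex(g,b)=\ex(g',b')+\ex(g'',b'')$.
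\item If each $g_a$ is $b$-homogeneous of weight $\tau_a$, then $\ex(g,b)=\sum_a\frac{\tau_a}{k_a(k_a-1)}$.
\item For every order, $\sum_i(w_i-1)=h(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take a common adapted basis and an order refining $b'$, and use \eqref{e:w} with $w_i\ge1$.

(ii) The $\omega$-initial space of $G_m(g)$ contains $G_m(\bar g)$, so the two agree by \eqref{e:hilb}. For an order which compares first $\omega\cdot\alpha$ and then $b\cdot\alpha$, the systems $g$ and $\bar g$ therefore have the same $w$. Since $G_m(\bar g)$ is $\omega$-graded, \eqref{e:w} is an equality for $\bar g$.

(iii), (iv) For an order refining $b$, put $P(z,y)=\sum_m\sum_{\alpha\in\Gamma_m}z^my^{b\cdot\alpha}$. Comparing leading terms gives
\[
\ex(g,b)+|b|=\lim_{z\to1^-}(1-z)\,\partial_y\log P(z,1).
\]
For each exponent $\alpha$, choose a polynomial with smallest exponent $\alpha$ lying in the smallest possible $G_m$. These polynomials form a basis of $\bC[T]$ compatible with both $G_\bullet$ and $\nu_b$. In (iii) both filtrations are tensor products, so $(1-z)P$ is multiplicative. In (iv) we have
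\[
P=\frac1{(1-z)\prod_i(1-zy^{b_i})}\prod_a\frac{1-z^{k_a}y^{\tau_a}}{1-z^{k_a-1}y^{\tau_a}}.
\]
Both assertions follow.

(v) As $G_m$ is graded, \eqref{e:wt} is an equality for $b\equiv1$ and any order. Now apply (iv).
\end{proof}

\subsection{Two bounds for the excess}

\begin{lemma}\label{l:flag}
Let $g$ be a regular sequence of $r$ forms on a space $U$ with basis $u_1,\dots,u_r$. Suppose that, for each $j$, the forms of degree at most $\kappa_j$ have no nonzero common zero on $U_j=\langle u_1,\dots,u_j\rangle$. Then there are numbers $m_j\ge1/(\kappa_j-1)$ with $\sum m_j=h(g)$ such that
\[
\ex(g,b)\le\sum_jm_j\,b(u_j)
\]
for every weight $b$ on $U$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:rules}(i) we may assume that the basis is adapted to $b$. Use the order which compares first $\alpha_r$, then $\alpha_{r-1}$, and so on. If $\varphi|_{U_j}\ne0$, then $\varphi$ and $\varphi|_{U_j}$ have the same smallest exponent.

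The ring $\bC[U_j]$ is finite over the subring generated by the forms of degree at most $\kappa_j$, say with generators of degree at most $D$. So $\xi_j^N$ is a combination of these generators times products of at least $(N-D)/\kappa_j$ of the forms. Hence it is the restriction of an element of $G_m$ with $m\le N-(N-D)/\kappa_j$. Letting $N\to\infty$ in Lemma \ref{l:ray} gives $w_j\ge\kappa_j/(\kappa_j-1)$. Take $m_j=w_j-1$ and use \eqref{e:w} and Lemma \ref{l:rules}(v).
\end{proof}

\begin{lemma}\label{l:block}
Let $g=(q_1,\dots,q_t,g')$ be a regular sequence of $e$ forms on $T$, where the $q_i$ are quadrics. Let $z_l,\eta_l\in T$, for $1\le l\le t$, and let $U\subset T$ be a subspace of dimension $e-t$. Assume that
\begin{enumerate}[(a)]
\item $q_i(z_l,\eta_m)$ is $1$ if $i=l=m$ and $0$ otherwise;
\item $q_i(z_l,z_m)=0$, unless $i=l=m=1$ and $z_1=\eta_1$;
\item for each $q_i$, the space $U$ is isotropic and orthogonal to all $z_l$ and $\eta_l$;
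\item $g'$ has no nonzero common zero on $U$.
\end{enumerate}
Then, for every weight $b$,
\[
\ex(g,b)\le\frac12\sum_l\big(b(z_l)+b(\eta_l)\big)+\ex(g'|_U,b|_U).
\]
\end{lemma}

\begin{proof}
The vectors $z_l,\eta_l$, with $z_1=\eta_1$ counted once if they coincide, are independent modulo $U$: pair a relation with $z_l$ and then with $\eta_l$, using $q_l$. Complete them and a basis of $U$ adapted to $b|_U$ to a basis of $T$. By Lemma \ref{l:rules}(i) we may assume that this basis is adapted to $b$.

Let $\omega$ be $0$ on $U$, $2$ on the $z_l$, $4$ on the $\eta_l$, and $7$ on the other basis vectors. If $z_1=\eta_1$, give this vector weight $3$ instead. The initial form of $q_l$ is then a multiple of the product of the coordinates of $z_l$ and $\eta_l$. The initial forms of $g'$ are $g'|_U$. Together they form a regular sequence, so parts (ii)--(iv) of Lemma \ref{l:rules} apply.
\end{proof}

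\section{General systems of forms}\label{s:forms}

Fix $d_1,\dots,d_c\ge2$ with $c\ge3$. We consider systems $g$ on $T=\bC^n$ with one form of each degree $2,\dots,d_j$ for each $j$, listed by increasing degree. So there are $e$ forms and $h(g)=h$. Let $Q\cong\bC^c$ be the space of linear combinations of the quadrics. We call the other $e-c$ forms \emph{higher}, and write $c_3$ for the number of cubics. For a subspace $\Lambda\subset T$ and a set of forms $\Sigma$, let $Z_\Lambda(\Sigma)$ be their common zero set in $\Lambda$. Put
\[
c_0=2\cdot10^4,\qquad t=\begin{cases}c&\text{if }c<c_0,\\1040&\text{if }c\ge c_0,\end{cases}\qquad R=4t^2 .
\]
Throughout, $n\ge Ce$ for a sufficiently large absolute constant $C$. In particular $n$ and $n/h$ are large compared with $t$ and $R$.

\subsection{Genericity conditions}

\begin{lemma}\label{l:generic}
Outside a $GL(T)$-invariant set of codimension greater than $n$, the system $g$ has the following properties, for all subspaces $A\subset B$ with $\dim A=i\ge1$ and all subspaces $\Lambda$ of dimension $\ell$.
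\begin{enumerate}
\item[(G1)] If $\codim B\le\frac32(i-1)$, then $q(A,B)\ne0$ for some $q\in Q$.
\item[(G2)] Every nonzero $q\in Q$ has rank at least $n-2\sqrt n$.
\item[(G3)] If $c\ge c_0$, $4R\le i\le n/4$ and $\codim B\le i$, then the elements of $Q$ of rank at most $R$ on $A\times B$ span a space of dimension less than $c/2$.
\item[(G4)] If $\ell\ge n/50$, then $\dim Z_\Lambda(g_1,\dots,g_a)\le\ell-a+800$ for all $a$, and $\dim Z_\Lambda(g)=\dim Z_\Lambda(Q)-(e-c)$. If $\ell\ge3n/4$, then $\dim Z_\Lambda(g)=\ell-e$.
\item[(G5)] If $j\le3c/4$ and $\ell\ge65n/c+2j$, then $\dim Z_\Lambda(Q)\le\ell-j$.
\item[(G6)] Let $Q'\subset Q$ have dimension $t$. If $1\le 2j-1\le e-c$ and $\ell\ge17\sqrt{n/c_3}+2(j+t)$, then the first $\max(2j-1,c_3)$ higher forms lower the dimension of $Z_\Lambda(Q')$ by at least $j$.
\end{enumerate}
In particular, $g$ is a regular sequence.
\end{lemma}

\begin{proof}
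In each case we show that the number of conditions imposed by a violation exceeds the number of auxiliary parameters by more than $n$.

(G1) Let $j=\dim B$ and $s=n-j$. Vanishing on $A\times B$ imposes $ij-\binom i2$ conditions on each of at least three quadrics, and the flag depends on $i(j-i)+js$ parameters. So we need
\[
j(2i-s-1)>\tfrac12i^2-\tfrac32i+s.
\]
The left side is at least $i(i+1)/2$, and the right side is less than $i^2/2$.

(G2) Corank greater than $2\sqrt n$ imposes more than $2n\ge n+c$ conditions.

(G3) A quadric of rank at most $R$ on $A\times B$ vanishes on $A'\times B$ for some $A'\subset A$ of codimension $R$. This imposes at least $\frac{3i}4\cdot\frac{5n}8$ conditions. At least $in/3$ remain after allowing for the choices of $A'$ and of the element of $Q$. A violation gives at least $c/2$ independent such quadrics, while the flag depends on at most $2in$ parameters.

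For the other properties we follow the usual argument for regularity conditions \cite{Puk}. Impose the forms one at a time, and say that a step \emph{fails} if the dimension of the zero set does not drop. If that dimension is $\ell'$, the new form, of degree $k$, then vanishes on one of finitely many irreducible cones of dimension $\ell'$. Such a cone has a linear projection onto $\bC^{\ell'}$, so this imposes at least $\binom{\ell'+k-1}k$ conditions. This is at least $\ell'^2/2$ for a quadric and at least $\ell'^3/6$ for a higher form. The conditions of different steps concern different forms, so they add up. In all the violations below $\ell'\ge\ell/2$, and $\Lambda$ depends on $\ell(n-\ell)$ parameters.

(G4) If $\ell\ge n/50$, then $801$ failures of quadrics, or one failure of a higher form, impose more than $2\ell n$ conditions. If $\ell\ge3n/4$, any failure imposes at least $(\ell-e)^2/2\ge n^2/4>\ell(n-\ell)+n$ conditions.

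(G5) A violation gives more than $c/4$ failures, so more than $c\ell^2/32>2\ell n$ conditions.

(G6) A violation gives at least $\max(j,c_3-j+1)\ge c_3/2$ failures, so at least $c_3\ell^3/96>3\ell n$ conditions. The space $Q'$ depends on at most $tc\le n$ parameters.
\end{proof}

\subsection{Choice of subspaces}

From now on $g$ satisfies (G1)--(G6). Fix a weight with $b_1\le\dots\le b_n$, and let $T_i$ be spanned by the first $i$ vectors of an adapted basis. Thus $b\le b_i$ on $T_i$.

Call integers $1\le i_l\le j_l\le n$, for $1\le l\le t$, \emph{admissible} if $n-j_1\le\frac32(i_1-1)$ and, for $l\ge2$,
\begin{align*}
&i_l+j_l\ge n+3\sqrt n&&\text{if }c<c_0,\\
&4R\le i_l\le n/4\ \text{ and }\ n-j_l\le i_l&&\text{if }c\ge c_0.
\end{align*}

\begin{lemma}\label{l:pairs}
For admissible $(i_l,j_l)$ there are independent $q_1,\dots,q_t\in Q$ and vectors $z_l\in T_{i_l}$, $\eta_l\in T_{j_l}$ satisfying (a) and (b) of Lemma \ref{l:block}.
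\end{lemma}

\begin{proof}
By (G1) there are $z_1\in T_{i_1}$ and $\eta_1\in T_{j_1}$ such that $q\mapsto q(z_1,\eta_1)$ is nonzero on $Q$. If $q(z_1,z_1)\ne0$ for some $q\in Q$, we take $\eta_1=z_1$. Let $Q'\subset Q$ be a general subspace of dimension $t$. Choose a basis of it with $q_1(z_1,\eta_1)=1$ and $q_i(z_1,\eta_1)=0$ for $i>1$. For $l\ge2$, every nonzero $q\in Q'$ has rank greater than $R$ on $T_{i_l}\times T_{j_l}$. This follows from (G2) if $c<c_0$ and from (G3) otherwise.

Suppose that $z_m,\eta_m$ have been chosen for $m<l$. Let $B\subset T_{j_l}$ be the subspace orthogonal to these $z_m$ for all of $Q'$; it has codimension at most $t^2$. The vectors $z\in T_{i_l}$ with $q(z,B)=0$ for some nonzero $q\in Q'$ form a set of codimension greater than $R-t^2-t\ge2t^2$. On the other hand,
\[
q_i(z,z)=q_i(z,z_m)=q_i(z,\eta_m)=0\qquad(i\le t,\ m<l)
\]
are at most $2t^2$ homogeneous equations. So they have a solution $z_l$ for which the linear forms $q_i(z_l,\cdot)$ are independent on $B$. Take $\eta_l\in B$ with $q_l(z_l,\eta_l)=1$ and $q_i(z_l,\eta_l)=0$ for $i\ne l$.
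\end{proof}

For a positive measure $\mu$ on $\{1,\dots,n\}$, write $\mu(b)=\sum_i\mu_ib_i$ and $\mu[x]=\sum_{i\le x}\mu_i$.

\begin{lemma}\label{l:measures}
Let $(i_l,j_l)$ be admissible. In each of the following cases there is a positive measure $\mu$ of mass $h-t$, with the stated properties, such that
\[
\ex(g,b)\le\frac12\sum_l(b_{i_l}+b_{j_l})+\mu(b).
\]
\begin{enumerate}[(i)]
\item If $c\ge c_0$: $\mu$ is supported in $[1,4n/5]$, and $\mu[n/40]\ge h-t-800$.
\item If $c\ge c_0$: $\mu$ is supported in $[1,4n/5]$, and $\mu[i]\ge10hi/n$ for $520n/h\le i\le n/40$.
\item If $c<c_0$: $\mu$ is supported in $[1,n/4]$, and $\mu[i]\ge(h-c)i/n$ for $68\sqrt n\le i\le n/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $Q'=\langle q_1,\dots,q_t\rangle$ and $z_l,\eta_l$ from Lemma \ref{l:pairs}. We construct vectors $u_j\in T_{p_j}$ for $1\le j\le e-t$, where $p_1\le p_2\le\cdots$. We also use sets of forms $Q'\subset\Sigma_1\subset\Sigma_2\subset\cdots$. We require that $U_j=\langle u_1,\dots,u_j\rangle$ satisfies (c) of Lemma \ref{l:block} and contains no nonzero common zero of $\Sigma_j$.

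Given $U_{j-1}$, let $\Lambda\subset T_{p_j}$ be the subspace orthogonal to $U_{j-1}$ and to all $z_l,\eta_l$, for all of $Q'$. It contains $U_{j-1}$ and has dimension $\ell\ge p_j-2t^2-tj$. Any vector in $Z_\Lambda(Q')$ outside $Z_\Lambda(\Sigma_j)+U_{j-1}$ can serve as $u_j$. One exists provided that
\begin{equation}\label{e:step}
\dim Z_\Lambda(\Sigma_j)\le\dim Z_\Lambda(Q')-j,
\end{equation}
and in particular if $\dim Z_\Lambda(\Sigma_j)\le\ell-j-t$.

Once all the $u_j$ are found, Lemmas \ref{l:block} and \ref{l:flag} give the required inequality. The measure $\mu$ puts mass $m_j\ge1/(\kappa_j-1)$ at $p_j$, where $\kappa_j$ is the largest degree in $\Sigma_j$.

By (G4), condition \eqref{e:step} holds when $\Sigma_j$ is the whole system and $p_j=\lfloor4n/5\rfloor$. If $c<c_0$, then $Q'=Q$ and it already holds with $p_j=\lfloor n/4\rfloor$. We make these choices for $j>J$. It remains to specify $J$ and the first $J$ steps.

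(i) Take $J=e-t-800$ and $p_j=\lfloor n/40\rfloor$. Let $\Sigma_j$ consist of $Q'$ and the first $j+t+800$ forms. Then (G4) gives \eqref{e:step}, and
\[
\mu[n/40]\ge\sum_{a>t+800}\frac1{k_a-1}\ge h-t-800.
\]

(ii), (iii) Put $\sigma=130n/h$ in (ii) and $\sigma=17\sqrt n$ in (iii). Take
\[
p_j=\lceil\sigma\rceil+3t^2+(t+2)j.
\]
Then $p_j\le n/4$ and $\ell\ge\sigma+2(j+t)$. For $i\ge4\sigma$, at least $\min(J,i/(3t))$ indices $j\le J$ have $p_j\le i$.

Suppose first that $c\ge c_0$ and $h\le2c$. Take $J=\lceil c/2\rceil$ and $\Sigma_j=Q$. Then (G5) gives \eqref{e:step}, and $m_j\ge1$ for $j\le J$. So $\mu[i]\ge\min(h/4,i/(3t))$ for $i\ge4\sigma$, which proves (ii) in this case.

Otherwise take $J=\lceil(e-c)/2\rceil$. Let $\Sigma_j$ consist of $Q'$ and the first $\max(2j-1,c_3)$ higher forms. If $e=c$ there is nothing to construct, so assume $c_3\ge1$. We have $\sigma\ge17\sqrt{n/c_3}$. This is clear in (iii), and in (ii) it follows from
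\[
\frac h2<h-c\le\sum_{d_j\ge3}\sqrt{d_j-1}\le\sqrt{c_3e}.
\]
Hence (G6) gives \eqref{e:step}, and $m_j\ge1/(k_{c+2j-1}-1)$ for $j\le J$. The numbers $1/(k_a-1)$ with $a>c$ are nonincreasing and have sum $h-c$. Therefore
\[
\mu[i]\ge(h-c)\min\Big(\frac12,\frac i{3te}\Big)\qquad(i\ge4\sigma).
\]
This proves (iii) and the rest of (ii).
\end{proof}

\subsection{The sharp bound}

\begin{proposition}\label{p:excess}
If $g$ satisfies (G1)--(G6), then $\ex(g,b)\le\frac hn|b|$ for every weight $b$.
\end{proposition}

\begin{proof}
We average the inequalities of Lemma \ref{l:measures} over admissible choices. This gives $\ex(g,b)\le\bar\mu(b)$ for a positive measure $\bar\mu$ of mass $h$. Since $b_1\le\dots\le b_n$, summation by parts shows that it is enough to arrange
\begin{equation}\label{e:goal}
\bar\mu[i]\ge hi/n\qquad(1\le i\le n).
\end{equation}

\smallskip
\noindent\textbf{Case 1:} $c\ge c_0$. Let $x_l$ be uniformly distributed between $(l-1)\frac n{2h}$ and $l\frac n{2h}$. Take $i_l=\lceil x_l\rceil$ and $j_l=n+1-i_l$; these are admissible. Use Lemma \ref{l:measures}(i) with probability $9/10$ and (ii) with probability $1/10$.

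For $i\le tn/(2h)=520n/h$, the indices $i_l$ alone give \eqref{e:goal}. For $520n/h\le i\le n/40$, it follows from (ii). For $n/40\le i\le4n/5$, it follows from (i), since $\frac9{10}(h-1840)\ge\frac45h$. For $i\ge4n/5$, the mass above $i$ comes only from the $j_l$ and is at most $h(n-i)/n$.

\smallskip
\noindent\textbf{Case 2:} $c<c_0$. Here $t=c$ and $h\le c_0(1+\log n)$. Put $s=\lceil3\sqrt n\,\rceil$ and $L=\lfloor n/(20h)\rfloor$. Then $L/(hs)$ is as large as we wish.

For $l\ge2$, let $x$ be a uniformly distributed integer with $L<x<n+s-L$, and take $\{i_l,j_l\}=\{x,n+s-x\}$. These pairs spread mass $c-1$ evenly over that range. The mass at each point lies between $(c-1)/n$ and $(c-\frac9{10})/n$.

For $l=1$, let $i_0$ be the least integer $i$ with $i+\lfloor\frac32(i-1)\rfloor\ge n$, so that $n/4<i_0\le2n/5+2$. Choose $i_1=i$ with probability $2h/n$ for $i\le L$ and $2/n$ for $L<i<i_0$; in these cases put $j_1=n-\lfloor\frac32(i_1-1)\rfloor$. These probabilities add up to less than $1$. With the remaining probability take $i_1=j_1=i_0$. Finally, use Lemma \ref{l:measures}(iii).

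For $i\le L$, the index $i_1$ alone gives \eqref{e:goal}. For $L<i<i_0$ we get
\[
n\bar\mu[i]\ge hL+c(i-L)+(h-c)i\ge hi .
\]
For $i\ge i_0$, put $y=n-i$ and $a=\lceil2y/3\rceil\le y$. The mass above $i$, multiplied by $n$, is at most
\[
a+(h-1)\min(a,L)+\big(c-\tfrac9{10}\big)\max(0,y-L+s),
\]
and we must bound this by $hy$. This is clear for $y\le L-s$. Otherwise put $m=\min(2y/3,L)$. Since $c\le h$, the expression is at most
\[
\tfrac23y+(h-1)m+\big(h-\tfrac9{10}\big)(y-m)+h(s+1)\le hy-\tfrac7{30}y+h(s+1)\le hy.\qedhere
\]
\end{proof}

\section{Delta invariants and Wronskians}\label{s:delta}

Let $X\subset\bP^{n+c}$ be any smooth complete intersection with all $d_j\ge2$, and put $V_m=H^0(X,\cO_X(m))$. For a prime divisor $E$ over $X$, let $A(E)$ be its log discrepancy. Let $\lambda_m(E)$ be the sum of the values of $\ord_E$ on a basis of $V_m$ compatible with $\ord_E$, and put
\[
S(E)=\lim_{m\to\infty}\frac{\lambda_m(E)}{m\dim V_m}.
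\]
If $X$ is Fano, then by \cite{BJ}
\begin{equation}\label{e:delta}
\delta(X)=\frac1{\iota_X}\inf_E\frac{A(E)}{S(E)}.
\end{equation}

Let $p\in X$ lie in a standard affine chart. There we identify $V_m$ with the restrictions to $X$ of polynomials of degree at most $m$. Expand the equations as $f_j=\sum_{k=1}^{d_j}f_{j,k}$, with $f_{j,k}$ homogeneous of degree $k$ in coordinates centred at $p$. The \emph{contact forms} $g_p$ are the restrictions of the $f_{j,k}$, $k\ge2$, to $T_pX=\{f_{1,1}=\dots=f_{c,1}=0\}$.

\begin{theorem}\label{t:wronskian}
Assume that for each $p\in X$ the contact forms $g_p$, in some chosen chart, are a regular sequence.
\begin{enumerate}[(i)]
\item For every prime divisor $E$ over $X$ there are a point $p\in X$ and a weight $b$ on $T_pX$ with
\[
|b|=A(E)\qquad\text{and}\qquad(n+1)S(E)\le|b|+\ex(g_p,b).
\]
\item The exceptional divisor $E_p$ of the blow-up of any point $p$ satisfies $(n+1)S(E_p)=n+h$.
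\end{enumerate}
\end{theorem}

\begin{proof}
For contact forms, the product in \eqref{e:hilb} telescopes to the Hilbert series of $X$. So $\dim G_m(g_p)=\dim V_m$.

(i) Realize $E$ on a smooth birational model $Y\to X$. Take a general point of $E$, with image $p\in X$, and local coordinates $s,y_2,\dots,y_n$ at it such that $E=\{s=0\}$. Put $O=\bC[[s]]$. Expanding in these coordinates and substituting
\[
s\mapsto s(1+u_1),\qquad y_i\mapsto u_i
\]
defines an $O$-algebra homomorphism $\psi$ from the coordinate ring of the chart of $X$, tensored with $O$, to $O[[u_1,\dots,u_n]]$. If $\varphi\in V_m$ has $\ord_E\varphi=\lambda$, then $s^\lambda$ divides $\psi(\varphi)$.

Setting $u=0$ gives an arc $\tilde p\in X(O)$ through $p$. Expand $f_j=\sum_{k\ge1}\tilde f_{j,k}$ in affine coordinates centred at $\tilde p$. As $X$ is smooth, the $\tilde f_{j,1}$ can be completed by $\xi_1,\dots,\xi_n$ to a basis of the $O$-linear forms. Let $\tilde g_{j,k}\in O[\xi]$ be the restriction of $\tilde f_{j,k}$ to $\{\tilde f_{1,1}=\dots=\tilde f_{c,1}=0\}$. Modulo $s$ these are the contact forms $g_p$.

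The linear part of $\psi(\xi)$ in $u$ is a matrix over $O$. Its determinant is, up to a unit, $s$ times the Jacobian of $Y\to X$ along the arc, so it has order $A(E)$. By the Smith normal form, after invertible $O$-linear changes of $\xi$ and of $u$ we have
\[
\psi(\xi_i)\equiv s^{b_i}u_i\pmod{(u)^2},\qquad\sum_i b_i=A(E).
\]
The reductions of the $\xi_i$ are coordinates on $T_pX$, and the $b_i$ define our weight $b$.

Consider the hypertangent polynomials $F_{j,k}=-\sum_{l<k}\tilde f_{j,l}$ for $2\le k\le d_j$. They have degree at most $k-1$, and on $X$ they agree with $\sum_{l\ge k}\tilde f_{j,l}$. In particular $\psi(\tilde f_{j,1})\in(u)^2$, and therefore
\[
\psi(F_{j,k})\equiv\tilde g_{j,k}(s^{b_1}u_1,\dots,s^{b_n}u_n)\pmod{(u)^{k+1}}.
\]
Choose a basis of $G_m(g_p)$ among the spanning products $\xi^\beta g_p^\gamma$. The corresponding products $\xi^\beta F^\gamma$ lie in $V_m\otimes O$. The lowest term in $u$ of $\psi(\xi^\beta F^\gamma)$ is the form $\xi^\beta\tilde g^\gamma$ evaluated at $\xi_i=s^{b_i}u_i$.

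Take $\Gamma_m$ for an order refining $b$. Let $W\in O$ be the determinant of the coefficients of $u^\alpha$, $\alpha\in\Gamma_m$, in the series $\psi(\xi^\beta F^\gamma)$. Since $G_m$ is graded, this matrix is block triangular with respect to the degree in $u$. In each diagonal block, remove the factor $s^{b\cdot\alpha}$ from the column $\alpha$. The result is invertible modulo $s$, because $G_m\to\bC^{\Gamma_m}$ is an isomorphism. Hence
\[
\ord_sW=\sum_{\alpha\in\Gamma_m}b\cdot\alpha=\wt_b(G_m).
\]

On the other hand, there are $\dim V_m$ products $\xi^\beta F^\gamma$, and they are $O$-linear combinations of a basis of $V_m$ compatible with $\ord_E$. So $s^{\lambda_m(E)}$ divides $W$. Thus $\lambda_m(E)\le\wt_b(G_m)$, and (i) follows on letting $m\to\infty$.

(ii) Form the same products $\xi^\beta F^\gamma$ at the point $p$ itself. Their leading terms at $p$ are a basis of $G_m(g_p)$. So they form a basis of $V_m$ compatible with $\ord_p$, and $\lambda_m(E_p)=\wt_b(G_m)$ for $b\equiv1$. Lemma \ref{l:rules}(iv) gives the claim.
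\end{proof}

\section{Main results}\label{s:results}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $P$ be the affine space of equations $f=(f_1,\dots,f_c)$, and fix a standard chart. The pairs $(p,f)$ with $p$ in the chart, $f(p)=0$ and the $df_j(p)$ independent form a variety $I$ of dimension $\dim P+n$. If $p$ and the linear terms $f_{j,1}$ are fixed, the contact forms are given by a surjective linear map of the remaining coefficients. By Lemma \ref{l:generic}, the pairs for which $g_p$ violates one of (G1)--(G6) have codimension greater than $n$ in $I$, so they do not dominate $P$. Hence, for general $X$, the contact forms at every point are a regular sequence satisfying (G1)--(G6).

Let $E$ be a prime divisor over $X$. Theorem \ref{t:wronskian}(i) and Proposition \ref{p:excess} give
\[
(n+1)S(E)\le\Big(1+\frac hn\Big)A(E).
\]
Since $A(E_p)=n$, Theorem \ref{t:wronskian}(ii) shows that equality holds for $E=E_p$, at every point $p\in X$. The theorem follows from \eqref{e:delta}.
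\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
For quadrics $e=h=c$. For cubics $e=2c$ and $h=3c/2$.
\end{proof}

\begin{thebibliography}{CDG26}

\bibitem[AZ22]{AZ22} H. Abban and Z. Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi \textbf{10} (2022).

\bibitem[AZ23]{AZ23} H. Abban and Z. Zhuang, \emph{Seshadri constants and K-stability of Fano manifolds}, Duke Math. J. \textbf{172} (2023).

\bibitem[AGP06]{AGP} C. Arezzo, A. Ghigi and G. P. Pirola, \emph{Symmetries, quotients and K\"ahler--Einstein metrics}, J. Reine Angew. Math. \textbf{591} (2006).

\bibitem[BJ20]{BJ} H. Blum and M. Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020).

\bibitem[Bou14]{Bou} S. Boucksom, \emph{Corps d'Okounkov}, S\'eminaire Bourbaki, Ast\'erisque \textbf{361} (2014).

\bibitem[CDG26]{CDG} L. Campo, K. DeVleming and T. Duarte Guerreiro, \emph{K-stability of complete intersections}, arXiv:2608.09293.

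\bibitem[FO18]{FO} K. Fujita and Y. Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. \textbf{70} (2018).

\bibitem[Hu26]{Hu} Y. Hu, \emph{K-stability of a class of smooth Fano complete intersections}, arXiv:2610.03311.

\bibitem[LX26]{LX} K. Liu and H. Xu, \emph{K\"ahler--Einstein metrics on quartic hypersurfaces}, arXiv:2611.38927.

\bibitem[LXZ22]{LXZ} Y. Liu, C. Xu and Z. Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. \textbf{196} (2022).

\bibitem[Puk13]{Puk} A. Pukhlikov, \emph{Birationally rigid varieties}, Math. Surveys Monogr. \textbf{190}, Amer. Math. Soc., 2013.

\bibitem[XZ26]{XZ} C. Xu and Z. Zhuang, \emph{Open problems in K-stability of Fano varieties}, arXiv:2601.15576.

\bibitem[Zhu20]{Zhu} Z. Zhuang, \emph{Birational superrigidity and K-stability of Fano complete intersections of index 1}, Duke Math. J. \textbf{169} (2020).

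\end{thebibliography}

\end{document}
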